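\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Type-II blow-up for arbitrary convex hypersurfaces]{Type-II curvature blow-up in mean curvature flow of arbitrary noncompact convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Mean curvature flow; convex hypersurfaces; Type-II singularities; arrival time.}
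\subjclass[2020]{53E10 (primary), 35K59 (secondary)}

\begin{abstract}
We describe the mean curvature flow of every complete convex hypersurface that vanishes at a finite time $T$. No symmetry and no asymptotic condition is assumed. Such a hypersurface lies in a cylinder $\RR^k\times D$ with $D$ compact. Unless it is the boundary of that cylinder, the following holds. (1) The curvature blows up at a Type-II rate which is given, with its constant, by a solution of the heat equation on $\RR^k$. (2) The blow-up at the tips is the product of $\RR^{k-1}$ and a bowl soliton if $k=1$, or if the curvature there is at most $\exp((T-t)^{-\kappa})$ with $\kappa<1$; this fails for $\kappa=1$ and $k\ge2$. (3) The same solution of the heat equation gives the shape of the whole hypersurface. We also find the slowest Type-II rate of convex mean curvature flow, which is $\sqrt T\,(T-t)^{-1}|\log(T-t)|^{-1/2}$.
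\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A family of hypersurfaces $\Gamma_t\subset\RR^{n+1}$, $n\ge2$, moves by mean curvature flow (MCF) if its normal velocity is its mean curvature vector. Let $h$ be the second fundamental form and $H$ the mean curvature. A singularity at time $T<\infty$ is of \emph{Type-I} if $(T-t)^{1/2}\sup_{\Gamma_t}|h|$ stays bounded, and of \emph{Type-II} otherwise. On a convex hypersurface $|h|\le H\le\sqrt n\,|h|$, so we measure curvature by $H$.

A closed convex hypersurface shrinks to a round point at the Type-I rate \cite{Hui84,GH}. Closed Type-II solutions, with a discrete set of rates, were constructed by Angenent and Vel\'azquez \cite{AV}. A noncompact convex hypersurface can instead escape to infinity in finite time, as in the work of S\'aez and Schn\"urer \cite{SS}. For each $\gamma>1/2$, Isenberg and Wu \cite{IW} constructed rotationally symmetric convex solutions, asymptotic to $\RR\times S^{n-1}$, whose curvature is comparable to $(T-t)^{-\gamma-1/2}$ and whose tip is modelled on the bowl soliton. Isenberg, Wu and Zhang \cite{IWZ} added the rate $(T-t)^{-1}$. In both papers the initial hypersurface is placed between specially built barriers. For graphs over a ball and certain rates, Maurer \cite{Mau} related the growth of the height to the initial asymptotics. Stability under perturbations, including nonsymmetric ones, has been studied numerically in \cite{GIKW}.

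In this paper we treat all convex initial hypersurfaces. A \emph{body} is a closed convex set $K$ with nonempty interior. Its boundary has a unique convex evolution $\Gamma_t=\p K_t$. We write $K_t=\{U\ge t\}$, where $U$ is the \emph{arrival time}, and call $\cT(K)=\sup U$ the \emph{vanishing time}. For a convex set without interior we put $\cT=0$. A body has \emph{bounded curvature} if it is a union of closed balls of one fixed radius. For smooth bodies this has the usual meaning, by Blaschke's rolling theorem.

Suppose that $T=\cT(K_0)<\infty$. By Lemma \ref{lem:structure} there are Euclidean coordinates
\[
(x,y)\in\RR^k\times\RR^m,\qquad k+m=n+1,\quad m\ge2,
\]
and a compact body $D\subset\RR^m$, which shrinks to $y=0$ at time $T$, such that $K_0$ lies in $Z=\RR^k\times D$ and $Z$ is a limit of translates of $K_0$. We call the $x$-directions \emph{horizontal}. A \emph{tip} is a point of $\Gamma_t$ with horizontal normal. In \cite{IW,IWZ} one has $k=1$, the body $D$ is a ball, and there is one tip. For $k\ge2$ the tips form a noncompact set, which lies over the boundary of an unbounded convex subset of $\RR^k$.

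For nonnegative functions we write $A\simeq B$ if for every $\eps>0$ there is $\delta>0$ such that $|A-B|\le\eps B$ wherever $\min(A,B)\le\delta$. Each slice $K_0^x=\{y:(x,y)\in K_0\}$ has its own vanishing time under MCF in $\RR^m$. A \emph{deficit function} is a convex Lipschitz function $f:\RR^k\to[0,\infty)$ with
\[
f(x)\simeq T-\cT(K_0^x).
\]
Given $f$, we solve the heat equation on $\RR^k$ up to time $T$ and put
\begin{equation}\label{eq:defR}
\begin{gathered}
V=e^{T\Delta}f,\qquad \cR(s)=\sup_{V(x)=s}\frac1{|\nabla V(x)|}\in(0,\infty],\\
\cR(\omega,s)=-\p_s^+\inf\{\omega\cdot x:V(x)\le s\}.
\end{gathered}
\end{equation}
The last quantity is defined when the infimum is finite. If $|\omega|=1$ and the infimum is attained at $x$, it equals $1/|\nabla V(x)|$. Up to $\simeq$, the function $V$ is just the heat evolution of $T-\cT(K_0^x)$; see Lemma \ref{lem:heat}.

\begin{thm}\label{thm:main}
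Let $K_0\subset\RR^{n+1}$ be a body with bounded curvature and finite vanishing time $T$, and suppose that $K_0\ne Z$. Then deficit functions exist, and for any one of them the following holds.
\begin{enumerate}
\item For each $\eps\in(0,1)$ and all sufficiently small $s=T-t$,
\begin{equation}\label{eq:rate}
(1-\eps)\,\cR\big((1+\eps)s\big)\le\sup_{\Gamma_t}H\le(1+\eps)\,\cR\big((1-\eps)s\big).
\end{equation}
The same inequalities relate $H(p)$ to $\cR(\omega,\cdot)$ at every tip $p\in\Gamma_t$ with inner unit normal $\omega$.

\item Let $p_i\in\Gamma_{t_i}$, $t_i\to T$ and $H_i=H(p_i)$. Suppose that $k=1$, or that
\begin{equation}\label{eq:subexp}
H_i\le\exp\big((T-t_i)^{-\kappa}\big)\quad\text{for some }\kappa<1.
\end{equation}
Then the flows $H_i(\Gamma_{t_i+t/H_i^2}-p_i)$ subconverge smoothly to a shrinking cylinder $\RR^k\times S^{m-1}$, or to the product of $\RR^{k-1}$ and the $m$-dimensional bowl soliton. If the $p_i$ are tips, the limit is the latter, with unit speed and with a tip at the origin. For every $k\ge2$ and $m\ge2$ the statement is false with $\kappa=1$.

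\item Uniformly for $(x,y)\in\Gamma_t$,
\begin{equation}\label{eq:profile}
\frac{|y|^2}{2(m-1)}+V(x)=(1+o(1))(T-t)\quad\text{as }t\nearrow T.
\end{equation}
At each fixed $t\in(0,T)$ the cylinder is approached at the rate $T-t-\cT(K_t^x)\simeq e^{t\Delta}f(x)$.
\end{enumerate}
If $K_0$ does not have bounded curvature, all of this holds for the flow restarted from $K_{t_0}$, for any $t_0\in(0,T)$.
\end{thm}

The curvature of a noncompact flow may become unbounded at spatial infinity before the flow vanishes. The next result covers this case too, and it applies to entire graphs.

\begin{thm}\label{thm:gap}
Let $K_0$ be any body with bounded curvature, and suppose that the curvature of $\Gamma_t$ first becomes unbounded at a finite time $T_1$. Then either $K_0$ is the product of a Euclidean space and a compact body, and the singularity is of Type-I, or
\begin{equation}\label{eq:gap}
\liminf_{t\nearrow T_1}\ (T_1-t)\,|\log(T_1-t)|^{1/2}\sup_{\Gamma_t}H\ \ge\ \sqrt{T_1}.
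\end{equation}
For a tubular neighborhood of a $k$-dimensional half-space, $1\le k\le n-1$, the limit exists and equality holds.
\end{thm}

Power rates are a special case of Theorem \ref{thm:main}.

\begin{cor}\label{cor:power}
In Theorem \ref{thm:main}, suppose that $T-\cT(K_0^x)\simeq\max(g(x),1)^{-\alpha}$, where $\alpha>0$ and $g:\RR^k\to\RR$ is concave and positively homogeneous of degree one. Then
\[
\sup_{\Gamma_t}H=(1+o(1))\,\alpha^{-1}\dist(0,\{g\ge1\})\,(T-t)^{-1-1/\alpha}.
\]
\end{cor}

For $k=1$, $g=x/\tilde A$ and $1/\alpha=\gamma-1/2$, the right side is asymptotic to $(\gamma-1/2)\tilde A(T-t)^{-\gamma-1/2}$. So the behavior found in \cite{IW} follows from the decay of the initial data alone.

The proof has three steps. Before a fixed time close to $T$, the distance from the cylinder to $K_t$ solves the linearized flow up to a small \emph{relative} error, however fast it decays. After that time, we use barriers whose slices are time translates of the flow of $D$. These two steps give \eqref{eq:profile}, and Hamilton's Harnack inequality \cite{Ham} then turns positions into speeds, as it does in \cite{ADS1}. Finally, an improvement-of-flatness iteration in the style of Savin \cite{Sav} shows that blow-up limits split off $\RR^{k-1}$, and the classification in \cite{BC,CHH,CHHW} identifies them. The threshold \eqref{eq:subexp} reflects the slow evolution of the quadratic mode on a cylinder, which is familiar from \cite{AV,ADS1}. We do not classify the limits beyond this threshold. For conformally flat Yamabe flow, a link between the decay to a cylinder and the Type-II rate was found in \cite{CDK}.

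Section \ref{sec:formal} collects facts on convex flows and derives the formal solution. Section \ref{sec:supersub} treats the interior and exterior regions, and Section \ref{sec:bounds} joins them. Section \ref{sec:tip} studies blow-up limits. The results above are proved in Section \ref{sec:proof}.

\section{Convex solutions and the construction of formal solutions}\label{sec:formal}

\subsection{Convex solutions}
Convergence of bodies means local Hausdorff convergence. The arrival time of a body $K$ is the supremum of the arrival times of the smooth compact strictly convex bodies in its interior. If $K$ contains a hyperplane, then $U\equiv\infty$ and $K$ does not move. Otherwise $U$ is finite and vanishes on $\p K$. We use the following standard facts; compare \cite{ADS2,BLL}.

\begin{itemize}
\item[(F1)] $U$ increases with $K$, and $\sqrt U$ is concave. The latter is the Harnack inequality \cite{Ham,BL}, and it passes to the supremum. If $U$ is finite, then $\Gamma_t$ is a smooth MCF for $0<t<\cT(K)$, with $H=1/|\nabla U|>0$.
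\item[(F2)] If bodies $K^i$ converge to a body $K$, their flows converge locally smoothly for $0<t<\cT(K)$, and $U_i\to U$ locally uniformly in the interior of $K$.
\item[(F3)] If $K$ is a union of balls of radius $\rho$, then $K_t$ is a union of balls of radius $\rho/2$ for $t\le c(n)\rho^2$.
\item[(F4)] On compact bodies in $\RR^m$, $m\ge2$, the function $\cT$ is continuous and strictly increasing, and each such body shrinks to a round point \cite{Hui84,GH}.
\end{itemize}

Smoothness and compactness in (F1) and (F2) follow from the interior estimates of \cite{EH}, since convex hypersurfaces are locally Lipschitz graphs. Uniqueness, which identifies the limit in (F2), follows from the avoidance principle \cite{Wh}, because $\p K$ has positive distance from its dilates about an interior point. Fact (F3) follows from the maximum principle for $h$ on compact approximations.

\begin{lemma}\label{lem:structure}
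If $T=\cT(K_0)<\infty$, there are a splitting $\RR^{n+1}=\RR^k\times\RR^m$ with $m\ge2$ and a compact body $D\subset\RR^m$ with $\cT(D)=T$, such that $Z=\RR^k\times D$ contains $K_0$ and is a limit of horizontal translates of $K_0$.
\end{lemma}

\begin{proof}
Let $\RR^m$ be the space of those $\xi$ for which $q\mapsto\xi\cdot q$ is bounded on $K_0$. Let $D$ be the closure of the projection of $K_0$ to $\RR^m$. If $K_0$ is bounded, then $K_0=D$. Otherwise $K_0$ has a recession direction $\omega$, which is orthogonal to $\RR^m$. As $j\to\infty$, the bodies $K_0-j\omega$ converge to $\RR\omega\times K'$, where $K'$ is the closure of the projection along $\omega$. The body $K'$ has the same $\RR^m$ and $D$. By induction on the dimension, $Z$ is a limit of horizontal translates. By (F1) and (F2), $T=\cT(Z)=\cT(D)$, and finiteness forces $m\ge2$.
\end{proof}

We write $S_t=\p D_t$, $\Sigma_t=\RR^k\times S_t$ and $\sigma=T-U_D$. Since $D_t$ shrinks to a round point at $0$, the function $\sigma$ is $C^2$ in the interior of $D$, and
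\begin{equation}\label{eq:sigma}
\sigma(0)=0,\quad\nabla^2\sigma(0)=\frac{I}{m-1},\quad\Delta\sigma-\nabla^2\sigma(N,N)=1,\quad N=\frac{\nabla\sigma}{|\nabla\sigma|}.
\end{equation}

\subsection{The formal solution}
Let $g'>0$ on $(0,\infty)$, and put $G=g\circ\sigma$ and $\Phi=G(y)+t+v(x,t)$. Along any MCF with unit normal $\nu=(\nu_x,\nu_y)$ one has $(\frac d{dt}-\Delta_{\Gamma_t})\Phi=\Phi_t-\Delta\Phi+\nabla^2\Phi(\nu,\nu)$. At a critical point of $\Phi|_{\Gamma_t}$ with $y\ne0$, the vector $\nu_y$ is parallel to $N$. So at such a point
\begin{equation}\label{eq:Phi}
\begin{split}
\Big(\frac d{dt}-\Delta_{\Gamma_t}\Big)\Phi={}&v_t-\Delta v+1-g'(\sigma)\\
&+\nabla^2v(\nu_x,\nu_x)-|\nu_x|^2\,\nabla^2G(N,N).
\end{split}
\end{equation}
At $y=0$ the Hessian of $G$ is a multiple of the identity, and \eqref{eq:Phi} holds with any unit vector $N$.

For $g(\sigma)=\sigma$, the set $\{\Phi\le T\}$ has slices $D_{t+v(x,t)}$. If we drop the terms quadratic in $\nu_x$, its boundary moves by MCF exactly when $v_t=\Delta v$. This is the formal solution behind \eqref{eq:profile}. We need two properties of the heat equation.

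\begin{lemma}\label{lem:heat}
Let $f\ge0$ be $\Lambda$-Lipschitz on $\RR^k$, and let $v=e^{t\Delta}f$ for $0<t\le T$.
\begin{itemize}
\item[(a)] For $a,\eps>0$ there is $R=R(a,\eps,\Lambda,T,k)$ such that, if $f<a$ on $B_R(x)$, then $e^{t\Delta}(f1_{\{f\ge a\}})(x)\le\eps v(x,t)$. If $\tilde f\simeq f$ is Lipschitz, or bounded and measurable, then $e^{t\Delta}\tilde f\simeq e^{t\Delta}f$ for each $t$.
\item[(b)] Let $s=v(0,T)>0$, $L=\log(1/s)$ and $0<\eta<1/10$. As $s\to0$, uniformly in $f$, we have $|\nabla v(0,T)|\le(1+o(1))s\sqrt{L/T}$ and
\[
|v|+|\nabla v|+|\nabla^2v|\le s^{1-3\eta}\quad\text{for }|x|\le\eta\sqrt{TL},\ T/2\le t\le T.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Move each point of $\{f\ge a\}$ toward $x$ by the distance $d=a/(2\Lambda)$, and take $R\ge2d$. This reduces $f$ by at most a factor $2$, and the polar volume element by at most a factor $2^{k-1}$. It increases the heat kernel by at least the factor $e^{dR/(4T)}$. This proves the first claim.

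If either $e^{t\Delta}f(x_i)$ or $e^{t\Delta}\tilde f(x_i)$ tends to zero, then $f(x_i+\cdot)$ and $\tilde f(x_i+\cdot)$ tend to zero locally uniformly. On $\{f\ge a\}$ we have $\tilde f\ge a'>0$, and $\tilde f\le Cf$ if $\tilde f$ is bounded. So this set is negligible in both integrals. On its complement, $\tilde f$ and $f$ agree up to a small relative error if $a$ is small.

(b) We have $f(z)\le C(1+|z|)$. Let $\mathcal G_t$ be the heat kernel. In the integral for $\nabla v(0,T)$, the region $|z|^2\ge4(1+\eps)TL$ contributes $o(s)$. Elsewhere $|\nabla\mathcal G_T|\le\sqrt{(1+\eps)L/T}\,\mathcal G_T$. For the second estimate, the region $|z|\ge4\sqrt{TL}$ contributes $O(s^2)$. Elsewhere $|\nabla^j\mathcal G_t(x-z)|\le CLe^{2\eta L}\mathcal G_T(z)$ for $j\le2$.
\end{proof}

\section{Supersolutions and subsolutions}\label{sec:supersub}

\subsection{Interior region}
The following comparison principle is valid up to the axis $y=0$, and so it includes the tips.

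\begin{lemma}\label{lem:comp}
Let $\sigma$ be a $C^2$ function on an open set $\Omega\ni0$ in $\RR^m$ which satisfies \eqref{eq:sigma} and
\[
0\le\sigma\le1,\quad\sigma>0\text{ for }y\neq0,\quad\nabla^2\sigma\le C_0,\quad c_0\sigma\le|\nabla\sigma|^2\le C_0\sigma.
\]
Let $U$ be the arrival time of a body, up to an additive constant. Let $Q\subset\RR^k$ be a closed cube, and suppose that $\cO=\{x\in Q,\ U\ge t_1\}$ is a compact subset of $Q\times\Omega$. Let $\p'\cO$ be the part of $\cO$ where $U=t_1$ or $x\in\p Q$. Put $E=T_*-\sigma-U$, where $T_*$ is a constant. Let $v$ solve the heat equation on $Q\times[t_1,\max_\cO U]$, with $|\nabla v|,|\nabla^2v|\le\beta\le1/2$.
\begin{itemize}
\item[(a)] If $\nabla^2\sigma\ge\beta$, and $E\ge v(x,U)$ on $\p'\cO$, then $E\ge v(x,U)$ on $\cO$.
\item[(b)] If $E\le v(x,U)$ on $\p'\cO$, then $E\le v(x,U)+\theta\log(1+1/\theta)$ on $\cO$, where $\theta=M\beta^2/c_0$ and $M=M(C_0)$.
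\end{itemize}
\end{lemma}

\begin{proof}
On $\Gamma_t$ we have $E-v=T_*-(\sigma+t+v)$. The top level set of $U$ has empty interior, so by continuity it suffices to work on the smooth hypersurfaces $\Gamma_t$.

For (a), take $g(\sigma)=\sigma$. Then \eqref{eq:Phi} is nonpositive, and the maximum of $\Phi$ is attained on $\p'\cO$.

For (b), take $g(\sigma)=\sigma-\theta\log(1+\sigma/\theta)$. Then $g'=\sigma/(\sigma+\theta)$ and $0\le\sigma g''\le g'$. So \eqref{eq:Phi} is at least
\[
1-g'-|\nu_x|^2(\beta+2C_0g').
\]
This is positive if $g'\le c:=1/(8C_0+8)$. If $g'\ge c$, then $1-g'\ge c\theta/\sigma$, while at a critical point $|\nu_x|^2\le|\nabla v|^2/|\nabla G|^2\le\beta^2/(c^2c_0\sigma)$. So it is positive in this case too, for large $M$. Hence the minimum of $\Phi$ is attained on $\p'\cO$. Finally, $0\le\sigma-g(\sigma)\le\theta\log(1+1/\theta)$.
\end{proof}

For $t_1$ close to $T$ and small $\beta$, both parts apply to $\sigma=T-U_D$ near $D_{t_1}$, with constants depending only on $m$. For a body $K\subset Z$ we always take $T_*=T$, so that $E=U_D-U\ge0$.

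\subsection{Exterior region}
From here to the end of Section \ref{sec:tip} we assume that $D$ has bounded curvature. Parametrize $S_t$ by normal motion. Near $t=0$ we have $|h|\le C$ and $|\nabla h|\le Ct^{-1/2}$ on $S_t$, so the metrics are uniformly equivalent and bounded in $C^1$. Linear heat equations on $S_t$ and $\Sigma_t$ can therefore be solved from continuous data at $t=0$, and they obey the strong maximum principle.

For a body $K\subset Z$, let $w(\cdot,t)$ be the restriction of $d=\dist(\cdot,K_t)$ to $\Sigma_t$. It is convex and $1$-Lipschitz in $x$. Let $\nu=\nabla d$ and $\kappa_j$ be the normal and the principal curvatures at the nearest point of $\Gamma_t$. Then $d_t=\sum\kappa_j$. The Hessian $\nabla^2d$ vanishes on $\nu$ and has eigenvalues $\kappa_j/(1+d\kappa_j)$ on $\nu^\perp$. Hence
\begin{equation}\label{eq:w}
(\p_t-\Delta_{\Sigma_t})w=\sum_j\frac{\kappa_j^2}{1+w\kappa_j}\,w+\nabla^2d(N,N)\ \ge0.
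\end{equation}

\begin{lemma}\label{lem:close}
Let $K^i\subset Z$ be bodies. Then $K^i\to Z$ under either of the following conditions.
\begin{itemize}
\item[(a)] $w_i(0,y_i,t_i)\to0$, where $y_i\in S_{t_i}$ and $t_i$ stays in a compact subset of $(0,T)$.
\item[(b)] $U_i(0,y_i)\to T$ for some points $y_i$.
\end{itemize}
\end{lemma}

\begin{proof}
If $K^i\not\to Z$, then along a subsequence $w_i(\cdot,0)\ge c>0$ on a fixed open subset of $\Sigma_0$. By \eqref{eq:w}, the $w_i$ have a uniform positive lower bound on each compact set of space-time with $0<t<T$. This excludes (a). For a fixed $t_1$ near $T$, it also gives $E_i\ge c'>0$ on $\Gamma^i_{t_1}$ over $Q=[-1,1]^k$. Apply Lemma \ref{lem:comp}(a) to a small multiple of $e^{-k\pi^2t/4}\prod_j\cos(\pi x_j/2)$. It shows that $T-U_i\ge E_i\ge c''>0$ on $K^i_{t_1}$ over $x=0$. This excludes (b).
\end{proof}

Call a body $K\subset Z$ \emph{$\delta$-admissible} if, for $0\le t\le\delta$, each point of $\Gamma_t$ within distance $\delta$ of $\Sigma_t$ lies on a ball of radius $\delta$ contained in $K_t$. A body with bounded curvature is admissible, by (F3).

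By Lemma \ref{lem:close} and (F2), for $t$ in a compact subset of $(0,T)$, the hypersurface $\Gamma_t$ is smoothly close to $\Sigma_t$ near every point where $w$ is small, uniformly in $K$. This has two consequences. First, after decreasing $\delta$, the ball condition holds up to any given time $t_1<T$. Second, for an arbitrary $K_0$ as in Lemma \ref{lem:structure}, the body $K_{t_0}\subset\RR^k\times D_{t_0}$ is admissible for each $t_0\in(0,T)$; apply the observation to $K_{t_0/2}$. \emph{It therefore suffices to prove Theorem \ref{thm:main} for admissible bodies.}

Suppose that $q\in\Gamma_t$ lies on a ball of radius $\delta$ in $K_t$, with outer normal $\nu$, and that $p\in\Sigma_t$ has outer normal $N$. The ball lies on one side of $T_p\Sigma_t$, so
\begin{equation}\label{eq:angle}
1-\nu\cdot N\le|p-q|/\delta.
\end{equation}

Let $\cS(t,t')$ be the solution operator of the linearized flow $\p_t-\Delta_{S_t}-|h|^2$ on $S_t$. The corresponding operator on $\Sigma_t$ is $\cP(t,t')=\cS(t,t')\,e^{(t-t')\Delta_x}$.

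\begin{lemma}\label{lem:mu}
There are a finite measure $\mu$ on $S_0$ with full support and a function $\vartheta(t)$, tending to $0$ as $t\nearrow T$, such that for every continuous $\varphi\ge0$ and $t\ge3T/4$,
\[
\Big|\frac{\cS(t,0)\varphi}{H}-\int\varphi\,d\mu\Big|\le\vartheta(t)\int\varphi\,d\mu\quad\text{on }S_t.
\]
\end{lemma}

\begin{proof}
The quotient $\psi=\cS(t,0)\varphi/H$ solves $\psi_t=\Delta\psi+2\nabla\log H\cdot\nabla\psi$. So its minimum increases and its maximum decreases. Put $t_j=(1-2^{-j})T$. The rescaled flow converges smoothly to a sphere, so the parabolic Harnack inequality holds with a uniform constant: a solution which is nonnegative from $t_j$ on, $j\ge1$, satisfies $\min\psi(t_{j+2})\ge c\max\psi(t_{j+1})$. Applied to $\psi-\min\psi(t_j)$, this shows that the oscillation decays geometrically. Hence $\psi$ tends to a constant, which is a positive linear functional $\int\varphi\,d\mu$. Applied to $\psi$ itself, it gives $\max\psi(t_2)\le c^{-1}\int\varphi\,d\mu$. This proves the estimate. With the strong maximum principle it also shows that $\mu$ has full support.
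\end{proof}

\begin{lemma}\label{lem:linear}
Let $K^i\to Z$ be $\delta$-admissible, and fix $t_1\in(0,T)$. Then, uniformly for $y\in S_{t_1}$,
\[
w_i(0,y,t_1)=(1+o(1))\,\big[\cP(t_1,0)w_i(\cdot,0)\big](0,y).
\]
\end{lemma}

\begin{proof}
We may assume that $K^i\ne Z$ and that the ball condition holds up to time $t_1$. We drop the index $i$. Where $w\le\delta$ we have $\kappa_j\le1/\delta$, and by \eqref{eq:angle},
\[
\nabla^2d(N,N)\le\delta^{-1}\big(1-(\nu\cdot N)^2\big)=\delta^{-1}|\nabla w|^2\le2\delta^{-2}w.
\]
Let $\tilde w=\chi(w)$, where $\chi$ is smooth and concave, $\chi(w)=w$ for $w\le\delta/2$, and $\chi$ is constant for $w\ge\delta$. By \eqref{eq:w},
\[
(\p_t-\Delta_{\Sigma_t}-|h_{\Sigma_t}|^2)\tilde w=\Theta\tilde w,\qquad|\Theta|\le C,
\]
on all of $\Sigma_t$, for $0<t\le t_1$. The maximum principle and Duhamel's formula give
\begin{gather}
\cP(t_1,t)\tilde w(t)\le C\tilde w(t_1),\label{eq:rough}\\
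\tilde w(t_1)-\cP(t_1,0)\tilde w(0)=\int_0^{t_1}\cP(t_1,t)\big[\Theta\tilde w(t)\big]\,dt.\label{eq:duhamel}
\end{gather}

Fix $\eps>0$. There is $a>0$, independent of $i$, such that $|\Theta|\le\eps$ wherever $\tilde w<a$ and $\eps\le t\le t_1$. Indeed, near points of this time range where $w\to0$, the hypersurface $\Gamma_t$ converges smoothly to $\Sigma_t$. So the sum in \eqref{eq:w} is $(|h_{\Sigma_t}|^2+o(1))w$. Also $\nabla^2w\to0$ on a fixed neighborhood, and since $w\ge0$, Taylor's formula gives $|\nabla w|^2=o(w)$.

Now evaluate \eqref{eq:duhamel} at $(0,y)$. By \eqref{eq:rough}, the times $t\le\eps$ and the set $\{\tilde w<a\}$ together contribute at most $C\eps\tilde w(0,y,t_1)$. Since $K^i\to Z$, for any fixed $R$ and large $i$ we have $\tilde w<a$ when $|x|\le R$ and $0\le t\le t_1$. Lemma \ref{lem:heat}(a), applied in the variable $x$, and \eqref{eq:rough} then give the same bound for the set $\{\tilde w\ge a\}$. Here $C$ does not depend on $\eps$. One more use of Lemma \ref{lem:heat}(a) replaces $\tilde w(0)$ by $w(0)$.
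\end{proof}

\section{Upper and lower bounds for the arrival time}\label{sec:bounds}

For a body $K\subset Z$ we define the convex function
\[
f_K(x)=\int_{S_0}\dist\big((x,y),K\big)\,d\mu(y).
\]
Its Lipschitz constant is at most $\mu(S_0)$. Since $\mu$ has full support, for each fixed $t>0$ we have $K^i\to Z$ if and only if $e^{t\Delta}f_{K^i}(0)\to0$.

\begin{prop}\label{prop:arrival}
Let $K^i\ne Z$ be $\delta$-admissible with $K^i\to Z$, and let $s_i=e^{T\Delta}f_{K^i}(0)$. Then
\begin{equation}\label{eq:arrival}
T-U_i(0,y_i)=(1+o(1))\big(\sigma(y_i)+s_i\big)\quad\text{whenever }y_i\to0.
\end{equation}
Moreover, for each $\eta'>0$ there is $\rho>0$ such that $0\le E_i\le s_i^{1-\eta'}$ on $B_\rho(0)\subset\RR^{n+1}$ for large $i$.
\end{prop}

\begin{proof}
Fix $t_1=T-\tau$ so close to $T$ that Lemma \ref{lem:comp} applies, $\vartheta=\vartheta(t_1)\in(0,1/2)$, and $\eta=30\sqrt{k\tau/T}<1/10$. We drop the index $i$ and put
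\[
v=e^{t\Delta}f_K,\quad L=\log(1/s),\quad b=s^{1-3\eta},\quad Q(r)=[-r,r]^k.
\]
By Lemma \ref{lem:heat}(b), $|v|+|\nabla v|+|\nabla^2v|\le b$ on $Q_*\times[t_1,T]$, where $Q_*=Q(30\sqrt{\tau L})$. In particular the translates $K-(x,0)$ converge to $Z$ uniformly for $x\in Q_*$. By (F2), $E\to0$ uniformly on $K_{t_1}$ over $Q_*$.

Let $(x,y')\in\Gamma_{t_1}$ with $x\in Q_*$, and let $y$ be the point of $S_{t_1}$ nearest to $y'$. By smooth convergence,
\[
E(x,y')=(1+o(1))\frac{|y-y'|}{H(y)}=(1+o(1))\frac{w(x,y,t_1)}{H(y)}.
\]
So Lemmas \ref{lem:mu} and \ref{lem:linear} give, for large $i$,
\begin{equation}\label{eq:match}
(1-2\vartheta)v\le E\le(1+2\vartheta)v\quad\text{on $\Gamma_{t_1}$ over }Q_*.
\end{equation}

We claim that there is $\beta_1=\beta_1(\tau,n)>0$ with the following property. Let $4b\le\beta\le\beta_1$, $\ell=\log(1/\beta)$ and $r=\sqrt{10\tau\ell}$. If $E\le\beta$ on $K_{t_1}$ over $Q=\bar x+Q(r)\subset Q_*$, then
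\begin{equation}\label{eq:local}
|E-v(\bar x,U)|\le2\vartheta\,v(\bar x,U)+\beta^{3/2}\quad\text{on $K_{t_1}$ over }\bar x.
\end{equation}
To prove this, put $\Lambda=\sqrt{\ell/(10\tau)}$ and
\[
\zeta=2\beta\,e^{\Lambda^2(t-t_1)-\Lambda r}\sum_{j=1}^k\cosh\big(\Lambda(x_j-\bar x_j)\big).
\]
This positive function solves the heat equation. Since $\Lambda r=\ell$ and $\Lambda^2\tau=\ell/10$, we have $\zeta\ge\beta$ on $\p Q$ and $\zeta(\bar x,t)\le2k\beta^{19/10}$. Its first two spatial derivatives are $O(\ell\beta^{9/10})$ on $Q$. By \eqref{eq:match}, Lemma \ref{lem:comp} applies to the barriers $(1\pm2\vartheta)v\pm\zeta$. The error in part (b) of that lemma is $O(\ell^3\beta^{9/5})$, and \eqref{eq:local} follows.

For large $i$ we have $E\le\beta_1$ over $Q_*$. By \eqref{eq:local}, a bound $E\le\beta_j$ improves to $E\le\beta_{j+1}=\max(\beta_j^{4/3},4b)$ when the half-side of the cube is reduced by $\sqrt{10\tau\log(1/\beta_j)}$. These losses form a geometric progression. Their sum, up to the step at which $4b$ is reached, is at most $8\sqrt{10\tau L}$. Hence $E\le4b$ on $K_{t_1}$ over $Q(4\sqrt{\tau L})$. For small $\tau$ this proves the last assertion of the proposition.

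Apply \eqref{eq:local} once more, with $\beta=4b$ and $\bar x=0$. We have $b^{3/2}=o(s)$, $|v(0,U)-s|\le kb\,(T-U)$ and $T-U=\sigma+E$. This gives \eqref{eq:arrival} up to a relative error $2\vartheta$, and we let $t_1\nearrow T$.
\end{proof}

\begin{lemma}\label{lem:deficit}
If $K$ is admissible, then $f_K$ is a deficit function. Moreover, $T-t-\cT(K_t^x)\simeq e^{t\Delta}f_K(x)$ for each fixed $t\in(0,\cT(K))$.
\end{lemma}

\begin{proof}
Suppose that $w=w(x,y,0)$ is small. By \eqref{eq:angle}, the interior ball at the nearest point of $K$ has $|\nu_x|^2\le2w/\delta$. Slicing this ball at $x$ gives
\begin{equation}\label{eq:slice}
w\le\dist(y,K^x)\le(w+\delta)|\nu_y|-\sqrt{\delta^2-(w+\delta)^2|\nu_x|^2}=(1+O(w))\,w.
\end{equation}
By \eqref{eq:slice} and (F4), each of the conditions $f_K(x_i)\to0$ and $\cT(K^{x_i})\to T$ is equivalent to $K^{x_i}\to D$. Assume that this holds. By \eqref{eq:angle}, the slices $K^{x_i}$ are eventually unions of balls of radius $\delta/2$. So the bodies $\RR^k\times K^{x_i}$ are admissible with a fixed constant. Apply \eqref{eq:arrival} to them, once with $y_i=0$ and once with $y_i$ the point where $K^{x_i}$ vanishes. The result is
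\[
T-\cT(K^{x_i})=(1+o(1))\int\dist(y,K^{x_i})\,d\mu(y)=(1+o(1))f_K(x_i).
\]
If $K^{x_i}=D$, all three terms vanish.

Now apply this to $K_t\subset\RR^k\times D_t$. The measure $\mu_t$ associated with $D_t$ satisfies $\int\cS(t,0)\varphi\,d\mu_t=\int\varphi\,d\mu$. By Lemmas \ref{lem:close} and \ref{lem:linear},
\[
T-t-\cT(K^x_t)\simeq\int w(x,\cdot,t)\,d\mu_t\simeq e^{t\Delta}f_K(x).\qedhere
\]
\end{proof}

Let $K_0\ne Z$ be admissible with $\cT(K_0)=T$. By Lemma \ref{lem:heat}(a), every deficit function gives $V\simeq e^{T\Delta}f_{K_0}>0$. If $(x_i,y_i)\in K_0$ and $U(x_i,y_i)\to T$, then $y_i\to0$, and $K_0-(x_i,0)\to Z$ by Lemma \ref{lem:close}. The same convergence holds if $V(x_i)\to0$. Hence $(x,0)\in K_0$ whenever $V(x)$ is small, and Proposition \ref{prop:arrival} gives
\begin{equation}\label{eq:global}
T-U(x,y)\simeq\frac{|y|^2}{2(m-1)}+V(x)\quad\text{on }K_0.
\end{equation}

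\section{Blow-up limits}\label{sec:tip}

In this section $K_0$ is as in \eqref{eq:global}, $p_i\in\Gamma_{t_i}$ and $t_i\to T$. We write $\Ent$ for the entropy, that is, the supremum of the Gaussian areas. Recall that $2>\Ent(S^1)>\Ent(S^2)>\cdots$; see \cite{St}.

The inradius of $K_{t_i}\cap B_r(p_i)$, divided by $r$, is continuous and nonincreasing in $r$. It tends to $1/2$ as $r\to0$, and it is at most $C\sqrt{T-t_i}/r$. Choose $r_i$ so that it equals $1/4$. Then $r_i\to0$.

\begin{lemma}\label{lem:limit}
The flows rescaled by $1/r_i$ about $(p_i,t_i)$ subconverge smoothly to a convex ancient flow with $H>0$ and entropy at most $\Ent(S^{m-1})$. In particular, $r_iH(p_i)$ subconverges to a positive number. If the limit body at time zero contains a $k$-dimensional half-space, the limit is $\RR^k\times S^{m-1}$ or the product of $\RR^{k-1}$ and a bowl soliton.
\end{lemma}

\begin{proof}
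For $t\le0$ the rescaled bodies contain a ball of radius $1/4$ inside $B_1(0)$. So they subconverge smoothly, by (F2). Fix $t_1<T$. By Huisken's monotonicity formula \cite{Hui90} and Lemma \ref{lem:close}(b), each Gaussian area of the limit is at most the Gaussian area of $\Sigma_{t_1}$ about the space-time point $(0,T)$. As $t_1\nearrow T$, this tends to $\Ent(S^{m-1})<2$. So the limit is not a slab, and by the choice of $r_i$ it is not a half-space. Hence $H>0$.

Under the last hypothesis the limit splits off $\RR^{k-1}$. The other factor is a noncompact, nonflat, convex ancient flow in $\RR^{m+1}$ with entropy below $2$. Its blow-down is therefore a cylinder $\RR^j\times S^{m-j}$ of multiplicity one, with $1\le j\le m-1$ \cite{Wa,BLL}. The entropy bound forces $j=1$. An ancient flow with this blow-down is a round cylinder, a bowl soliton or an ancient oval \cite{CHH,CHHW}; see \cite{BC} for the noncollapsed convex case. The oval is excluded because it is compact.
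\end{proof}

To find the half-space we use an iteration. Put $\sigma_\rho(y)=\rho^{-2}\sigma(\rho y)$, and consider polynomial solutions of the heat equation of the form
\[
P(x,t)=a\cdot x+\tfrac12\,x\cdot Ax+t\tr A.
\]

\begin{lemma}\label{lem:improve}
For each $\eta\in(0,1)$ there are $\lambda\in(0,1/8)$, $C<\infty$ and $\beta_*>0$ with the following property. Let $\rho,\beta\le\beta_*$, $|a|+|A|\le\beta$ and $\beta^{2-\eta}\le\eps\le\beta$. Let $u$ be, up to an additive constant, the arrival time of a body containing $B_1\subset\RR^{n+1}$, and suppose that
\begin{equation}\label{eq:flat}
|u+\sigma_\rho+P(x,-\sigma_\rho)|\le\eps\quad\text{on }B_1.
\end{equation}
Then there are a rigid motion $\cM$ within $C\eps$ of the identity, a constant $c$, and a polynomial $P'$ with $|a'-a|+|A'-A|\le C\eps$, such that
\[
|u\circ\cM+c+\sigma_\rho+P'(x,-\sigma_\rho)|\le\lambda^2\eps/2\quad\text{on }B_\lambda.
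\]
Given $(0,y_0)\in B_1$, one can arrange that $\cM^{-1}(0,y_0)$ has $x$-coordinate zero.
\end{lemma}

\begin{proof}
It suffices to prove the conclusion along a subsequence of any sequence of data with $\rho,\beta\to0$, with $\lambda$ and $C$ depending only on $n$. Put $\varphi_i=(u+\sigma_\rho+P(x,-\sigma_\rho))/\eps$, so that $|\varphi_i|\le1$. We omit the index $i$ from the other data.

\emph{Step 1: convergence off the axis.} Near a point with $y\ne0$, the level sets of $u$ are convex and lie within $O(\beta)$ of those of $-\sigma_\rho$. By \cite{EH} they are graphs with uniform smooth bounds. The difference of the two graph functions solves a linear uniformly parabolic equation. Hence
\begin{equation}\label{eq:offaxis}
u+\sigma_\rho=O(\beta)\quad\text{in }C^\infty_{\rm loc}(B_1\setminus\{y=0\}).
\end{equation}
Both $u$ and $-\sigma_\rho$ solve $\Delta u-|\nabla u|^{-2}\nabla^2u(\nabla u,\nabla u)=-1$. The linearization $\mathcal L$ of this equation at $-\sigma_\rho$ is parabolic, with $t=-\sigma_\rho$ as time. It acts on functions of $(x,t)$ as $\Delta_x-\p_t$, so it annihilates $P(x,-\sigma_\rho)$. Thus $\mathcal L\varphi_i=O(\beta^2/\eps)\to0$ in $C^\infty_{\rm loc}$. A subsequence converges smoothly off the axis to a function $\varphi$ with $|\varphi|\le1$ and
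\begin{equation}\label{eq:lin}
\varphi_t=\Delta_x\varphi+r^{-2}\Delta_{S^{m-1}}\varphi,\qquad r=|y|,\quad t=-\frac{r^2}{2(m-1)}.
\end{equation}

\emph{Step 2: expansion of the limit.} Write $\varphi=\psi_0(x,t)+\psi_1(x,t)\cdot y+\varphi^\perp$, where $\varphi^\perp$ contains the spherical harmonics of degree at least two. By \eqref{eq:lin}, $\psi_0$ and $\psi_1$ solve the heat equation, and $r^{-2m/(m-1)}\|\varphi^\perp\|_{L^2(S^{m-1})}$ is a subsolution. For $|x|\le3/4$ and $r\le1/2$, all three are bounded by a power of $1/|t|$.

They are in fact uniformly bounded for $|x|\le1/2$ and $r\le1/2$. To see this, multiply by a cutoff in $x$ and use Duhamel's formula at a time $t<0$. The cutoff terms at time $t'<t$ carry a weight $O(e^{-c/(t-t')})$, which is $O(e^{-c/|t'|})$. So $\psi_0$ and $\psi_1$ are smooth up to $t=0$, with uniform interior bounds. Interior estimates for \eqref{eq:lin} at scale $r$ give $|\varphi^\perp|\le Cr^{2m/(m-1)}$. Therefore, for $q=(x,y)\in B_{1/4}$,
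\begin{equation}\label{eq:taylor}
\varphi=c_1+\tilde P(x,t)+y\cdot(b+Wx)+O(|q|^{2+\alpha}),\qquad\alpha=\min\Big(1,\frac2{m-1}\Big).
\end{equation}
Here $\tilde P$ has the same form as $P$, and all coefficients and constants are bounded in terms of $n$.

\emph{Step 3: uniform convergence on $B_{1/4}$.} Let $|\bar x|\le1/4$, and fix a small $d>0$. We use Lemma \ref{lem:comp} with $Q=\bar x+[-d,d]^k$, $t_1=-d^3$ and $E=-\sigma_\rho-u$. By convexity, $|y|\le Cd^{3/2}$ on $\cO$ for large $i$. We have
\[
E-P(x,u)=-\eps\varphi_i+O(\beta^2).
\]
The part of $\p'\cO$ where $u=t_1$ stays away from the axis, so there $\varphi_i=\varphi(\bar x,0)+O(d)+o(1)$. On the rest of $\p'\cO$ we have $|\varphi_i-\varphi(\bar x,0)|\le2$. So we may use the barriers
\[
P-\eps\varphi(\bar x,0)\pm\eps\Big(Cd+3d^{-2}\big(|x-\bar x|^2+2k(t+d^3)\big)\Big).
\]
For fixed $d$ their derivatives are $O(\beta)$, and $\beta^2\log(1/\beta)=o(\eps)$. Hence $|\varphi_i-\varphi(\bar x,0)|\le Cd+o(1)$ on $\cO$ over $\bar x$, uniformly in $\bar x$. With Step 1 this gives uniform convergence.

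\emph{Step 4: the rigid motion.} Choose
\[
\cM(x,y)=(x,y)+(m-1)\eps\,(-W^{\mathsf T}y,\ b+Wx)+O(\eps^2).
\]
Then $\sigma_\rho\circ\cM=\sigma_\rho+\eps\,y\cdot(b+Wx)+o(\eps)$, while $P(x,-\sigma_\rho)$ changes by $O(\beta\eps)$. Both statements remain true if $\cM$ is composed with a horizontal translation of size $O(\eps)$, and this gives the last assertion of the lemma. Put $P'=P-\eps\tilde P$ and $c=-\eps c_1$. By \eqref{eq:taylor}, the error on $B_\lambda$ is at most $(C\lambda^{2+\alpha}+o(1))\eps$. We choose $\lambda$ with $C\lambda^\alpha\le1/4$.
\end{proof}

\begin{prop}\label{prop:split}
Under \eqref{eq:subexp}, each limit body in Lemma \ref{lem:limit} contains a horizontal $k$-dimensional half-space at time zero.
\end{prop}

\begin{proof}
Write $p=p_i=(x_p,y_p)$ and $s=T-t_i$. Choose $\eta\in(0,1/10)$ with $(1-2\eta)^2>\kappa$. By \eqref{eq:global} and Proposition \ref{prop:arrival}, there is a fixed $\rho_0\le\beta_*$ such that $0\le E\le s^{1-\eta}$ on $B_{\rho_0}(x_p,0)$ for large $i$. Put
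\[
\beta=s^{1-2\eta},\quad\rho_j=\lambda^j\rho_0,\quad\eps_j=\max\big(2^{-j}\rho_0^{-2}s^{1-\eta},\,\beta^{2-\eta}\big),\quad J=\lfloor\beta^{-1+2\eta}\rfloor.
\]
Then $\sum_{j\le J}\eps_j=o(\beta)$.

The function $u_0=\rho_0^{-2}(U((x_p,0)+\rho_0\,\cdot)-T)$ satisfies \eqref{eq:flat} with $(\rho,P,\eps)=(\rho_0,0,\eps_0)$. We apply Lemma \ref{lem:improve} and rescale by $1/\lambda$ repeatedly. At step $j$ we have coordinates with unit length $\rho_j$, in which $p=(0,y_j)$ and the rescaled arrival time $u_j$ satisfies \eqref{eq:flat} with $(\rho_j,P_j,\eps_j)$. We stop at the first $j$ with
\[
|y_j|>\lambda/4\quad\text{or}\quad|a_j|>\beta/2.
\]
As long as $j\le J$, we have $|A_j|=o(\beta)$, and the coordinates have turned by an angle $o(1)$. So the lemma applies until we stop or reach $J$. Up to and including the last step, $|y_j|\le1/2$ and $|a_j|\le\beta/\lambda$.

If step $J$ were reached, $U$ would have oscillation $O(\rho_J^2)$ on $B_{\rho_J/2}(p)$. The concavity of $\sqrt U$ would give $1/H(p)=|\nabla U(p)|\le C\rho_J$. Then $\log H(p)\ge cs^{-(1-2\eta)^2}$, which contradicts \eqref{eq:subexp}. So we stop at some $j=j(i)<J$. For fixed $j$ we have $y_j\to0$ and $a_j=o(\beta)$. Hence $j(i)\to\infty$, and $\sigma_{\rho_j}\to|y|^2/(2(m-1))$. After passing to a subsequence, there are two cases.

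Suppose that $|y_j|$ stays away from zero. By \eqref{eq:offaxis}, $H(p)$ is comparable to $1/\rho_j$, and the limit hypersurface contains an open piece of a cylinder $\RR^k\times S^{m-1}$ with horizontal axis. It is connected and real analytic, so it is that cylinder.

Suppose that $y_j\to0$. Then $|a_j|>\beta/2$, and we may assume that $-a_j/|a_j|\to\omega$. By \eqref{eq:flat},
\[
u_j(p)\le\eps_j=o(\beta),\qquad u_j(x,0)\ge-a_j\cdot x-o(\beta)\quad(|x|<1).
\]
So any limit of $\rho_j^{-1}(K_{t_i}-p)$ contains the half-ball $\{(x,0):|x|<1,\ \omega\cdot x>0\}$. Since $u_j(p)\to0$, the set $\{u_j\ge u_j(p)\}\cap B_1$ lies within $o(1)$ of the axis. Hence $r_i/\rho_j\to0$. By convexity, the limit of $r_i^{-1}(K_{t_i}-p)$ contains the cone over the half-ball.
\end{proof}

The next example shows that the range $\kappa<1$ cannot be enlarged.

\begin{prop}\label{prop:sharp}
For $k\ge2$ and $m\ge2$ there is a body with tips $p_j\in\Gamma_{t_j}$, $t_j\to T$, such that $H(p_j)\le\exp((T-t_j)^{-1})$ and the blow-up limit is the product of $\RR^{k-2}$ and the $(m+1)$-dimensional bowl soliton.
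\end{prop}

\begin{proof}
By taking products we may assume that $k=2$. Write $z=(x_2,y)\in\RR^{m+1}$. Let $O_t=\{\sigma_O\le-t\}$, $t<0$, be the noncollapsed $O(1)\times O(m)$-symmetric ancient oval \cite{HH}. By \cite{ADS1}, as $t\to-\infty$ we have $|t|^{-1/2}O_t\to\RR\times D$, where $D$ is the ball of radius $\sqrt{2(m-1)}$, and
\[
\max_{O_t}|y|^2=2(m-1)|t|\Big(1+\frac{1+o(1)}{\log|t|}\Big).
\]
The function $\sigma_O$ is convex by the Harnack inequality, so $|\nabla\sigma_O|^2\ge c\min(\sigma_O,1)$. Its Hessian is bounded by the curvature estimates of \cite{HK}, so $|\nabla\sigma_O|^2\le C\sigma_O$. For large $j$ put
\[
s_j=3/j,\quad\varrho_j^2=(1-s_j)e^{-j},\quad C_j=\varrho_jO_{-e^j},\quad\sigma_j=\varrho_j^2\sigma_O(\cdot/\varrho_j),\quad\xi_j=e^{10j}.
\]
The body $C_j$ lies in the interior of $\RR\times D$, has diameter $O(e^{j/2})$, and vanishes at time $1-s_j$. Also $C_j\to\RR\times D$. Choose indices $j_1<2j_1<j_2<2j_2<\cdots$ so that each $C_{j_l}$ contains the bodies with earlier indices. Let $K_0$ be the closed convex hull of the sets $[\xi_j,\infty)\times C_j$ over these indices. Then $Z=\RR^2\times D$ and $T=1$.

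Let $p_j=(2\xi_j,0)$. Apply Lemma \ref{lem:comp}(b) in $\RR\times\RR^{m+1}$ to the body $[\xi_j,\infty)\times C_j$, with
\[
t_1=0,\quad T_*=1-s_j,\quad Q=[\tfrac32\xi_j,\tfrac52\xi_j],\quad v=4\xi_j^{-2}\big((x_1-2\xi_j)^2+2t\big).
\]
Here $c_0=ce^{-j}$ and $\beta=4/\xi_j$. By (F1), on a ball of fixed radius about $p_j$,
\begin{equation}\label{eq:ovallower}
U\ge1-s_j-\sigma_j(z)-O(e^{-9j}).
\end{equation}

Now let $j=j_l$. Then $K_0\subset\{\dist(z,C_j)\le Ce^{-19j}x_1\}$, because this convex set contains all the generating sets. So the slices $\{x_1=\text{const}\}$ near $p_j$ lie in $(1+Ce^{-9j})C_j$. A slice of a convex flow has normal speed $H/|\nu_z|$, which is at least its own mean curvature. Hence $U$ is at most the arrival time of the slice, and \eqref{eq:ovallower} is an equality up to $O(e^{-9j})=o(\varrho_j^2)$.

It follows that the flows rescaled by $1/\varrho_j$ about $p_j$ and $t_j=U(p_j)$ converge to $\RR\times O_t$, which has Gaussian density $\Ent(S^m)$ at the origin, and that $r_j/\varrho_j\to0$. By symmetry $p_j$ is a tip, and its inner normal is a recession direction. We repeat the proof of Lemma \ref{lem:limit} with $\RR\times\p O_t$ in place of $\Sigma_t$. The blow-up limit has entropy at most $\Ent(S^m)$ and contains a half-line along its inner normal. So it is the $(m+1)$-dimensional bowl.

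Finally, \eqref{eq:ovallower} gives $U(p_{2j})-U(p_j)\ge s_j/3$. Since $\sqrt U$ is concave, $H(p_j)\le C\xi_{2j}/s_j$. Hence $\log H(p_j)\le64/(T-t_j)$ for large $j$. Dilating $K_0$ by the factor $1/10$ gives the stated bound.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

For a convex function $F$ with infimum zero, put $X_F(\omega,s)=\inf\{\omega\cdot q:F(q)\le s\}$. As a function of $s>0$ this is identically $-\infty$, or it is finite, convex and nonincreasing. In the second case put $\cR_F(\omega,s)=-\p_s^+X_F(\omega,s)$. Let $\cR_F(s)$ be the supremum of $\cR_F(\omega,s)$ over such unit vectors $\omega$.

\begin{lemma}\label{lem:convex}
Suppose that $\{F\le s\}$ is closed, is not the whole space, and has a neighborhood on which $F$ is smooth. If $|\omega|=1$ and $X_F(\omega,s)$ is attained at $q$, then $\cR_F(\omega,s)=1/|\nabla F(q)|$. Moreover, $\cR_F(s)=\sup_{F=s}1/|\nabla F|$.
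\end{lemma}

\begin{proof}
At $q$ we have $F=s$ and $\nabla F=-|\nabla F|\,\omega$. The line $q+\RR\omega$ provides a smooth function which touches the convex function $X_F(\omega,\cdot)$ from above at $s$, with slope $-1/|\nabla F(q)|$. This proves the first claim. Every point of $\{F=s\}$ arises in this way, so $\cR_F(s)\ge\sup_{F=s}1/|\nabla F|$. Conversely, let $s<F(q')\le s+d$, and let $q$ be the nearest point of $\{F\le s\}$. By convexity $|\nabla F(q)|\,|q'-q|\le d$, which gives the opposite inequality.
\end{proof}

Thus $\cR_V$ agrees with \eqref{eq:defR}. By Lemma \ref{lem:heat}(b), $|\nabla V|\le(1+o(1))s\sqrt{|\log s|/T}$ on $\{V\le s\}$. Hence, uniformly for unit vectors $\omega$,
\begin{equation}\label{eq:lower}
\cR(s)\ge\cR(\omega,s)\ge(1-o(1))\frac{\sqrt T}{s\,|\log s|^{1/2}}\quad\text{as }s\searrow0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
As explained in Section \ref{sec:supersub}, we may assume that $K_0$ is admissible and that $D$ has bounded curvature. The existence of deficit functions and part (3) follow from Lemma \ref{lem:deficit}, Lemma \ref{lem:heat}(a) and \eqref{eq:global}.

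For part (1), consider the convex function $F=2\sqrt T(\sqrt T-\sqrt U)$ on $K_0$. On $\Gamma_t$ we have $F=(1+o(1))(T-t)$ and $1/|\nabla F|=\sqrt{t/T}\,H$. By Lemma \ref{lem:convex} it suffices to compare $\cR_F$ with $\cR_V$.

Fix $0<\delta\ll\eps$. By \eqref{eq:global}, for small $s$ the projection of $\{F\le s\}$ to $\RR^k$ lies between $\{V\le(1-\delta)s\}$ and $\{V\le(1+\delta)s\}$. Also $|y|\le C\sqrt s$ on $\{F\le s\}$. So for every unit vector $\omega=(\omega_x,\omega_y)$,
\[
X_V\big(\omega_x,(1+\delta)s\big)-C\sqrt s\le X_F(\omega,s)\le X_V\big(\omega_x,(1-\delta)s\big)+C\sqrt s.
\]
By convexity, $\cR_F(\omega,s)$ lies between the difference quotients of $-X_F(\omega,\cdot)$ over $[s,(1+\frac\eps2)s]$ and over $[(1-\frac\eps2)s,s]$. We insert the last display and use the convexity of $X_V$ to obtain
\begin{align*}
\cR_F(\omega,s)&\le(1+6\delta/\eps)\,\cR_V\big(\omega_x,(1-\eps)s\big)+C/(\eps\sqrt s),\\
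\cR_F(\omega,s)&\ge(1-6\delta/\eps)\,\cR_V\big(\omega_x,(1+\eps)s\big)-C/(\eps\sqrt s).
\end{align*}
For horizontal $\omega$ the last terms are negligible by \eqref{eq:lower}. This gives the statement about tips and, on taking the supremum, the lower bound in \eqref{eq:rate}. For the upper bound we use $\cR_V(\omega_x,\cdot)\le|\omega_x|\cR_V(\cdot)$ and \eqref{eq:lower}.

For part (2), each limit body contains a horizontal $k$-dimensional half-space. For $k=1$ this is because $K_t$ has a horizontal recession direction. Under \eqref{eq:subexp} it is Proposition \ref{prop:split}. Lemma \ref{lem:limit} now identifies the limit, and (F2) extends the convergence to positive times. The recession cone of the limit is a $k$-plane or a $k$-dimensional half-space, so it is horizontal. Hence the cylinder has no horizontal normal, and the product with the bowl has horizontal normals only at its tips. The speed is one because $H=1$ at the origin. The last assertion of (2) is Proposition \ref{prop:sharp}.
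\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
If $\cT(K_0)=T_1$, the alternative follows from (F4), \eqref{eq:rate} and \eqref{eq:lower}. In general, let $K'$ be a limit of translates $K_0-q_i$ with $q_i\in K_0$. It is a body with bounded curvature. By (F2) and (F3), $\cT(K')\ge T_1$ and $\sup_{\Gamma'_t}H\le\sup_{\Gamma_t}H$ for $t<T_1$. Call a body \emph{split} if it is the product of a Euclidean space and a compact body. Assume that $K_0$ is not split. It suffices to find a limit $K'$ which is not split and has $\cT(K')\le T_1$.

Choose $p_i\in\Gamma_{t_i}$ with $t_i\nearrow T_1$ and $H(p_i)\to\infty$, and pass to a limit $K''$ of $K_0-p_i$. By (F2), $\cT(K'')\le T_1$. So we may assume that $K''=\RR^k\times D''$ with $D''$ compact and $\cT(D'')=T_1$. Write $p_i=(x_i,y_i)$ in this splitting.

Every recession direction of $K_0$ is one of $K''$, and so is horizontal. Hence the slices of $K_0$ are compact, and its projection $\Omega\subset\RR^k$ is closed. If $\Omega=\RR^k$, then every horizontal direction would be a recession direction, and $K_0$ would be split. So $d_i=\dist(x_i,\p\Omega)$ is finite, and $d_i\to\infty$.

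The function $\phi(x)=\max_y\sqrt{U(x,y)}$ is concave and nonnegative on $\Omega$, and $\phi(x_i)\to\sqrt{T_1}$ by (F1) and (F2). Suppose that $|x-x_i|\le d_i/2$ and $\phi(x)^2<T_1$, and let $q$ be a point where the maximum defining $\phi(x)$ is attained. Then $\nabla\sqrt U(q)$ is horizontal and is a supergradient of $\phi$ at $x$. So its length is at most $2\phi(x)/d_i$, which means that $H(q)\ge d_i/(4T_1)$. By the definition of $T_1$, it follows that $\phi\ge\sqrt{T_1}-o(1)$ on $B_{d_i/2}(x_i)$. Concavity then gives
\[
\phi\le\sqrt{T_1}+o(1)\quad\text{on }\Omega\cap B_{2d_i}(x_i).
\]

Let $x_i-d_i\omega_i$ be a point of $\p\Omega$ nearest to $x_i$, and let $q_i\in K_0$ lie over it. Pass to limits $\omega_i\to\omega$ and $K_0-q_i\to K'$. The last display and (F2) give $\cT(K')\le T_1$. The directions of $q_i-p_i$ subconverge to a recession direction of $K''$, which is horizontal and therefore equals $-\omega$. So $K'$ contains the ray $\RR_+\omega$. It also lies in $\{\omega\cdot x\ge0\}$. Hence $K'$ is not split, and \eqref{eq:gap} is proved.

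Finally, let $K_0$ be a tubular neighborhood of $\{x_1\ge0,\ y=0\}$. There is a deficit function which depends only on $x_1$ and is positive exactly for $x_1<0$. The integral formula for $V$ gives $\log(1/V)=(1+o(1))x_1^2/(4T)$ and $|\nabla V|\ge x_1V/(2T)$ as $x_1\to\infty$. So equality holds asymptotically in \eqref{eq:lower}. By \eqref{eq:rate}, $\sup_{\Gamma_t}H$ is finite for $t$ near $T$. By Lemma \ref{lem:convex}, $\sqrt t\,\sup_{\Gamma_t}H$ is nondecreasing. Hence $T_1=T$, and \eqref{eq:rate} gives equality in \eqref{eq:gap}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:power}]
Let $f=g^{-\alpha}$ where $g\ge1$, and $f=1+\alpha(1-g)$ elsewhere. This is a deficit function. The gradient of $\log f$ is bounded and tends to zero as $g\to\infty$. Also $V\ge f$ by Jensen's inequality. So $V\simeq f$ by dominated convergence. The comparison in the proof of part (1) therefore applies with $f$ in place of $V$. For $s<1$ we have $\{f\le s\}=s^{-1/\alpha}\{g\ge1\}$, and hence
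\[
\cR_f(s)=\alpha^{-1}s^{-1-1/\alpha}\sup_{|\omega|=1}\ \inf_{g(x)\ge1}\omega\cdot x=\alpha^{-1}\dist(0,\{g\ge1\})\,s^{-1-1/\alpha}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADS1} S. Angenent, P. Daskalopoulos and N. Sesum, \emph{Unique asymptotics of ancient convex mean curvature flow solutions}, J. Differential Geom. 111 (2019), 381--455.

\bibitem{ADS2} S. Angenent, P. Daskalopoulos and N. Sesum, \emph{Dynamics of convex mean curvature flow}, arXiv:2305.17272.

\bibitem{AV} S. Angenent and J. J. L. Vel\'azquez, \emph{Degenerate neckpinches in mean curvature flow}, J. Reine Angew. Math. 482 (1997), 15--66.

\bibitem{BL} T. Bourni and M. Langford, \emph{Differential Harnack inequalities via concavity of the arrival time}, arXiv:1912.06623.

\bibitem{BLL} T. Bourni, M. Langford and S. Lynch, \emph{Collapsing and noncollapsing in convex ancient mean curvature flow}, arXiv:2106.06339.

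\bibitem{BC} S. Brendle and K. Choi, \emph{Uniqueness of convex ancient solutions to mean curvature flow in $\RR^3$}, Invent. Math. 217 (2019), 35--76; \emph{Uniqueness of convex ancient solutions to mean curvature flow in higher dimensions}, Geom. Topol. 25 (2021), 2195--2234.

\bibitem{CDK} B. Choi, P. Daskalopoulos and J. King, \emph{Type II singularities on complete non-compact Yamabe flow}, J. Reine Angew. Math. 772 (2021).

\bibitem{CHH} K. Choi, R. Haslhofer and O. Hershkovits, \emph{Ancient low-entropy flows, mean-convex neighborhoods, and uniqueness}, Acta Math. 228 (2022), 217--301.

\bibitem{CHHW} K. Choi, R. Haslhofer, O. Hershkovits and B. White, \emph{Ancient asymptotically cylindrical flows and applications}, Invent. Math. 229 (2022), 139--241.

\bibitem{EH} K. Ecker and G. Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. 105 (1991), 547--569.

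\bibitem{GH} M. Gage and R. S. Hamilton, \emph{The heat equation shrinking convex plane curves}, J. Differential Geom. 23 (1986), 69--96.

\bibitem{GIKW} D. Garfinkle, J. Isenberg, D. Knopf and H. Wu, \emph{A numerical stability analysis of mean curvature flow of noncompact hypersurfaces with Type-II curvature blowup}, I and II, arXiv:2105.06613 and arXiv:2206.01890.

\bibitem{Ham} R. S. Hamilton, \emph{Harnack estimate for the mean curvature flow}, J. Differential Geom. 41 (1995), 215--226.

\bibitem{HH} R. Haslhofer and O. Hershkovits, \emph{Ancient solutions of the mean curvature flow}, Comm. Anal. Geom. 24 (2016), 593--604.

\bibitem{HK} R. Haslhofer and B. Kleiner, \emph{Mean curvature flow of mean convex hypersurfaces}, Comm. Pure Appl. Math. 70 (2017), 511--546.

\bibitem{Hui84} G. Huisken, \emph{Flow by mean curvature of convex surfaces into spheres}, J. Differential Geom. 20 (1984), 237--266.

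\bibitem{Hui90} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.

\bibitem{IW} J. Isenberg and H. Wu, \emph{Mean curvature flow of noncompact hypersurfaces with Type-II curvature blow-up}, J. Reine Angew. Math. 754 (2019); arXiv:1603.01664.

\bibitem{IWZ} J. Isenberg, H. Wu and Z. Zhang, \emph{Mean curvature flow of noncompact hypersurfaces with Type-II curvature blow-up. II}, Adv. Math. 367 (2020); arXiv:1911.07282.

\bibitem{Mau} W. Maurer, \emph{Smooth convergence to the enveloping cylinder for mean curvature flow of complete graphical hypersurfaces}, arXiv:2104.00057.

\bibitem{SS} M. S\'aez and O. C. Schn\"urer, \emph{Mean curvature flow without singularities}, J. Differential Geom. 97 (2014), 545--570.

\bibitem{Sav} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007), 557--578.

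\bibitem{St} A. Stone, \emph{A density function and the structure of singularities of the mean curvature flow}, Calc. Var. Partial Differential Equations 2 (1994), 443--480.

\bibitem{Wa} X.-J. Wang, \emph{Convex solutions to the mean curvature flow}, Ann. of Math. 173 (2011), 1185--1239.

\bibitem{Wh} B. White, \emph{The avoidance principle for noncompact hypersurfaces moving by mean curvature flow}, Calc. Var. Partial Differential Equations 63 (2024).

\end{thebibliography}

\end{document}
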